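# Four-manifolds with infinitely many geometries of positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $k$, the manifold $\mathbb{RP}^4\# k(S^2\times S^2)$ carries metrics of positive Ricci curvature with unbounded eta invariant. Its moduli spaces of metrics of positive Ricci curvature and of positive scalar curvature therefore have infinitely many components. We also construct infinitely many pairwise non-bordant metrics of positive scalar curvature on a single closed spin 4-manifold, answering a question of Kazaras, Ruberman and Saveliev.

## 1. Introduction

For a closed manifold $M$, let $\mathcal M^{\rm scal}(M)$ and $\mathcal M^{\rm Ric}(M)$ be the spaces of metrics of positive scalar curvature (psc) and of positive Ricci curvature, modulo all diffeomorphisms. Write $H=S^2\times S^2$.

In dimensions 2 and 3, $\mathcal M^{\rm Ric}$ is empty or connected. The space of psc metrics on a closed orientable 3-manifold is empty or contractible [BK]. In every odd dimension $\ge5$, both moduli spaces can have infinitely many components [KS, BG, DG, D]. Dessai [D] also announces even-dimensional examples obtained by plumbing.

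In dimension four, the best previous results on components are the following.

* Ruberman [Ru] found non-orientable manifolds with $\mathcal M^{\rm scal}$ disconnected.
* Mrowka, Ruberman and Saveliev [MRS] showed that, for a non-trivial space form $S^3/G$ and any $N$, there is $k_N$ such that $\mathcal M^{\rm scal}\big((S^1\times S^3/G)\#k_NH\big)$ has at least $N$ components.
* Kazaras, Ruberman and Saveliev [KRS] proved that these metrics are not psc-bordant. The manifold changes with $N$, and they left open whether one 4-manifold can carry infinitely many non-bordant psc metrics [KRS, §5].

Gauge theory detects components of the space of psc metrics on simply connected 4-manifolds [Ru, AR], recently including $S^4$ [KPT]. Those components are related by diffeomorphisms, so they coincide in the moduli space. To my knowledge, no closed 4-manifold was known for which either moduli space has infinitely many components.

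A psc metric $g$ on a closed $\mathrm{Pin}^+$ 4-manifold $M$ has an integer invariant $\nu(g)=4\eta(g)$, recalled in §2.3. Modulo 16 it is the class $[M]\in\Omega_4^{\mathrm{Pin}^+}=\mathbb Z/16$.

**Theorem A.** *Let $X$ be a closed connected non-orientable smooth 4-manifold with $\pi_1X=\mathbb Z/2$ and $w_2(X)=0$, for example $\mathbb{RP}^4$. There is $k_0$ such that the following holds for each $k\geq k_0$ and $M=X\#kH$. Every sufficiently large integer congruent to $\pm[X]$ modulo 16 equals $|\nu(g)|$ for some metric $g$ of positive Ricci curvature on $M$.*

*In particular, $\mathcal M^{\rm Ric}(M)$ and $\mathcal M^{\rm scal}(M)$ have infinitely many connected components.*

**Theorem B.** *Let $X$ be a closed connected spin 4-manifold with a psc metric and $b_1(X)=1$. Suppose $\pi=\pi_1X$ contains commuting elements $z,c$, where $z$ generates $H_1(X)/\mathrm{torsion}$ and $c$ has finite order and is non-trivial in some finite quotient of $\pi$.*

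*Then, for each sufficiently large $k$, the space $\mathcal M^{\rm scal}(X\#kH)$ has infinitely many components. For a suitable spin structure, the psc metrics on $X\#kH$ represent infinitely many classes in the psc bordism group $\Omega_4^{\mathrm{spin},+}(B\pi)$.*

Taking $X=S^1\times S^3/G$ answers the question of [KRS]. The lower bounds on $k$ are not explicit, and the method gives no information about simply connected manifolds.

Both proofs use the Dehn fillings of one compact manifold with flat boundary. The fillings differ by powers of a single diffeomorphism of the boundary. Once a power of it extends over a stabilization of the manifold, all its iterates extend over the *same* stabilization. So a fixed number of copies of $H$ identifies infinitely many fillings, while their eta invariants grow linearly.

For Theorem A we must also make the fillings and their stabilizations Ricci-positive. We start from the periodic Schwarzschild metric, whose end has one very short circle, and perform surgery on that circle with pairs of Taub–NUT centres.

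Ricci-positive surgery on short circles goes back to Sha and Yang [SY], and Dehn filling under Ricci curvature conditions to Anderson [An]. The periodic Schwarzschild metric also appears as a blow-up limit of Ozuch's Einstein manifolds with growing fundamental group [O].

## 2. Tools

### 2.1. Stable diffeomorphisms

Let $B$ be either $B\mathrm{Spin}\times B\pi$ or the space classifying tangential $\mathrm{Pin}^+$ structures. Call a compact connected 4-dimensional $B$-manifold $Q$ *reduced* if $Q\to B$ is an isomorphism on $\pi_1$. Since $\pi_2B=0$, this map is then a normal 1-smoothing. We use Kreck's theorem [Kr, Theorem 2]:

**(K)** *Let $Q_0,Q_1$ be reduced, and let $f:\partial Q_0\to\partial Q_1$ be a diffeomorphism of $B$-manifolds; the boundaries may be empty. If $Q_0\cup_f-Q_1$ is null-bordant over $B$, then $f$ extends to a diffeomorphism $Q_0\#aH\to Q_1\#bH$ for some $a,b$.*

**Lemma 1.** *Let $Q$ be reduced and let $f$ be a diffeomorphism of the $B$-manifold $\partial Q$. Suppose its mapping torus has finite order $d$ in $\Omega_4(B)$. Then there is $k_0$ such that $f^{nd}$ extends to a diffeomorphism of $Q\#kH$ for all $k\ge k_0$ and all $n\in\mathbb Z$.*

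*Proof.* The untwisted double of $Q$ bounds. So $Q\cup_{f^d}-Q$ is bordant, up to sign, to the mapping torus of $f^d$. That mapping torus is bordant to $d$ copies of the mapping torus of $f$, hence bounds. By (K), $f^d$ extends, with $a=b=:k_0$ by Euler characteristics. Stabilize the extension further and take its powers. ∎

### 2.2. The torus and its fillings

Let $T=\mathbb R^3/\mathbb Z^3$ have coordinates $(x,y,t)$ and lattice basis $\mathbf x,\mathbf y,\mathbf t$. The maps
$$\psi(x,y,t)=(x+y,y,t),\qquad \tau(x,y,t)=(x+\tfrac12,y,-t)$$
commute, and $\tau$ is a free orientation-reversing involution.

Give $T$ the spin structure whose spinors, in a translation-invariant frame, are **periodic in $x$ and $t$ and antiperiodic in $y$**. It is preserved by $\psi$ and $\tau$. It extends across the collapse of a circle direction exactly when that direction is antiperiodic.

Let $F_p\cong T^2\times D^2$ be obtained from $T\times[0,1]$ by collapsing the circles of direction $\mathbf y+p\mathbf x$ in $T\times\{0\}$. The spin structure extends over $F_p$. The involution $\tau$ extends freely, because it shifts the circle-valued function $x-py$ by $\frac12$. The map $\psi^p$ identifies $F_0$ equivariantly with $F_p$.

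We have $F_0\cup_TF_0=T^2\times S^2$. For $p>0$,
$$F_0\cup_TF_p=Y_p\times S^1_t,\qquad Y_p=S^3/\mathbb Z_p=L(p,1),$$
where translation in $x$ is the Hopf action on $Y_p$. This action lifts to spinors.

The Dirac operator of the round $S^3$ has eigenvalues $\pm(n+\frac32)$, $n\geq0$. As representations of $SU(2)\times SU(2)$, its eigenspaces are $\mathrm{Sym}^{n+1}\otimes\mathrm{Sym}^n$ and $\mathrm{Sym}^{n}\otimes\mathrm{Sym}^{n+1}$. Summing characters gives the standard equivariant eta invariant of the lifted Hopf rotation:
$$\eta_{e^{i\phi}}(S^3)=\pm\frac1{2\sin^2(\phi/2)},\qquad 0<\phi<2\pi. \tag{1}$$
The sign depends only on the orientation.

### 2.3. The Pin⁺ eta invariant

Let $M=\widetilde M/\tau$ be a non-orientable Riemannian 4-manifold with orientation cover $\widetilde M$. A $\mathrm{Pin}^+$ structure on $M$ amounts to a spin structure on $\widetilde M$ and a parallel unitary lift $\hat\tau$ of $\tau$ to spinors such that:

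* $\hat\tau^2=1$;
* $\hat\tau\,c(v)=c(\tau_*v)\,\hat\tau$, where $c$ is Clifford multiplication and $c(v)^2=-|v|^2$;
* $\hat\tau$ commutes with the quaternionic structure.

On $T\times I$, with coordinate $r\in I$ and an invariant metric, we use
$$(\hat\tau\varphi)(x,y,t,r)=\Gamma\,\varphi(x+\tfrac12,y,-t,r). \tag{2}$$
Here $\Gamma$ is Clifford multiplication by the unit volume element of the $(r,x,y)$ directions. We have $\hat\tau^2=1$, because $\Gamma^2=1$ and spinors are periodic in $x$.

For closed $M$, let $\eta$ be the eta invariant of the Dirac operator on $\hat\tau$-invariant spinors, and set $\nu=4\eta$. We use two results.

**(G)** (Gilkey [Gi]) *On a closed even-dimensional manifold, $\eta$ is constant along smooth paths of invertible self-adjoint Dirac-type operators.*

**(S)** (Stolz [St]) *The invariant $4(\eta+\dim\ker)\bmod 16$ defines an isomorphism $\Omega_4^{\mathrm{Pin}^+}\to\mathbb Z/16$, taking $\mathbb{RP}^4$ to $\pm1$.*

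By the Lichnerowicz formula, $\nu$ is therefore a locally constant integer on psc metrics. Also $\nu\equiv\chi(M)\bmod 2$, since both sides are bordism invariants and they agree on $\mathbb{RP}^4$.

If $\pi_1M=\mathbb Z/2$, the two $\mathrm{Pin}^+$ structures are given by $\pm\hat\tau$. The chirality operator anticommutes with both $\hat\tau$ and the Dirac operator, so the two structures give opposite values of $\nu$. Hence **$|\nu|$ is a continuous integer-valued function on $\mathcal M^{\rm scal}(M)$**.

### 2.4. Curvature

In dimension four put $P_g(v)=2\nabla^2v+(\Delta v)g$, where $\Delta=\operatorname{tr}\nabla^2$. The conformal change formula gives
$$\operatorname{Ric}(e^{-2v}g)\ \ge\ \operatorname{Ric}(g)+P_g(v)-2|dv|^2g. \tag{3}$$

We also use the following gluing theorems [P, BWW, RW].

**(P)** *Suppose two compact Ricci-positive manifolds are glued by an isometry of their boundaries, and the sum of the outward second fundamental forms is positive definite. Then the metric can be smoothed to a Ricci-positive one in an arbitrarily thin collar. The same holds for psc if the sum of the mean curvatures is positive.*

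The smoothing is an interpolation in the normal coordinate. It preserves symmetries and can be performed in compact families.

## 3. Proof of Theorem B

Let $Z$ be a closed spin psc 4-manifold, $\gamma\in H^1(Z;\mathbb Z)$ a class that is primitive on each component, and $\alpha$ a flat unitary bundle of rank $n$. In [MRS] these data define the periodic invariant $\tilde\xi_\alpha=\frac12(\eta_\alpha-n\eta)$.

This invariant is additive under disjoint union. By [KRS, Theorem B], it is invariant under spin psc bordisms over which $\gamma$ and $\alpha$ extend. On a Riemannian product $Y\times S^1$ it is the corresponding Atiyah–Patodi–Singer invariant of $Y$ [MRS]. Holonomy along $S^1$ does not affect this formula, since it only rotates the variable in the defining contour integral.

Let $m$ be the order of $c$. Form $X\#F_0$ and perform spin surgeries on two circles representing $\mathbf t z^{-1}$ and $\mathbf x c^{-1}$. Call the result $Q$. Since $z$ and $c$ commute, $\pi_1Q=\pi$. Thus $Q$ is reduced for $B=B\mathrm{Spin}\times B\pi$.

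On $\partial Q=T$, the map to $B\pi$ is given by
$$\mathbf t\mapsto z,\qquad \mathbf x\mapsto c,\qquad \mathbf y\mapsto1.$$
It factors through $B\Lambda$, where $\Lambda=\mathbb Z\times\mathbb Z/m$. The diffeomorphism $\psi^m$ preserves the spin structure and, up to homotopy, the map to $B\Lambda$. Its mapping torus thus defines a class in $\Omega^{\rm spin}_4(B\Lambda)$. This class has finite order, because its signature is zero and $H_4(\Lambda;\mathbb Q)=0$.

Put $M_p=Q\cup_TF_p$ for $p$ divisible by $m$. By Lemma 1 there is $d$ such that, for all large $k$,
$$M_p\#kH\cong M_0\#kH\qquad\text{for all }p\in dm\mathbb Z.$$
The manifold $M_0$ is bordant over $B$ to $X\sqcup(T^2\times S^2)$, and hence to $X$. By (K), each sufficiently large stabilization $M$ of $X$ is therefore diffeomorphic to a stabilization of every $M_p$ with $p\in dm\mathbb Z$. Fix such an $M$.

For each such $p>0$, this exhibits $M$ as the result of spin surgeries over $B\pi$, of codimension at least three, on $X\sqcup(Y_p\times S^1)$. Start with a fixed psc metric on $X$ and the round product metric on $Y_p\times S^1$. By [GL, Ga], the trace of the surgeries is a psc bordism to a metric $g_p$ on $M$.

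Choose a finite quotient $\pi\to G$ in which $c$ survives. Let $\alpha$ be the regular representation of $G$, of rank $n$, and let $\gamma(z)=1$. By (1),
$$\big|\tilde\xi_\alpha(M,g_p)-\tilde\xi_\alpha(X)\big|
=\frac1{4p}\sum_{i=1}^{p-1}\frac{n-\operatorname{tr}\alpha(c^i)}{\sin^2(\pi i/p)}\ \ge\ \frac{np}{4\pi^2}.$$
For the inequality, all terms are non-negative and we kept the term $i=1$.

For a psc metric $g$ and an oriented spin structure $\mathfrak s$ on $M$, define $\Xi_{\mathfrak s}(g)$ as the maximum of $|\tilde\xi_\alpha|$ over the two primitive classes $\gamma$ and the finitely many homomorphisms $\pi_1M\to G$. It depends only on the psc bordism class over $B\pi$.

There are finitely many $\mathfrak s$, so $\Xi_{\mathfrak s}(g_p)$ is unbounded for some $\mathfrak s$. This proves the bordism statement. The function $\max_{\mathfrak s}\Xi_{\mathfrak s}$ is diffeomorphism invariant and unbounded. It is locally constant because isotopic psc metrics are concordant. This proves the statement about components. ∎

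## 4. A Ricci-positive manifold with a short boundary circle

The rest of the paper proves Theorem A.

**Proposition 2.** *There are constants $K,\delta,\ell_0>0$ with the following properties.*

(i) *The metric*
$$g_\infty=e^{-2\delta r^{2K}}\Big(r^{-1/2}(dr^2+d\bar x^2)+r(d\bar y^2+d\bar t^2)\Big)$$
*is Ricci-positive for $0<r\le5$. At $r=5$, its outward principal curvatures in the directions $\bar x,\bar y,\bar t$ are $-\kappa_1,\kappa_2,\kappa_2$, with $\kappa_2>\kappa_1>0$.*

(ii) *For large $L$ there is a compact Ricci-positive manifold $W(L)$, depending smoothly on $L$, with boundary $T$. It has a collar $T\times[\frac12,5]$ on which the metric is $g_\infty$, where*
$$\bar x=2\pi x/L,\qquad(\bar y,\bar t)=\ell_0L^{-1/4}(y,t). \tag{4}$$

(iii) *The spin structure extends over $W(L)$, and $\tau$ extends to a free isometric involution. The group $\pi_1W(L)$ is generated by $\mathbf x$, and $\chi(W(L))=4$.*

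*Proof.* **Step 1: a Ricci-flat orbifold.** We use the equal-rod Riemannian periodic Schwarzschild metric of Myers and Korotkin–Nicolai [My, KN]; see also [KRWY, O]. In Weyl coordinates $\rho\ge0$, $z\in\mathbb R/2\pi\mathbb Z$, it is
$$g=\rho\,(e^{U}d\phi_1^2+e^{-U}d\phi_2^2)+\rho^{-1/2}e^{2\lambda}(d\rho^2+dz^2),$$
where
$$U=-\frac4\pi\sum_{n\ge1\text{ odd}}\frac{K_0(n\rho)\sin nz}{n},\qquad
\lambda_\rho=\frac\rho4(U_\rho^2-U_z^2),\qquad\lambda_z=\frac\rho2U_\rho U_z.$$
Here $K_0$ is the modified Bessel function and $\lambda\to0$ as $\rho\to\infty$.

For a suitable common period $\ell$ of $\phi_1,\phi_2$, this is a smooth complete Ricci-flat metric. On $\rho=0$, the circle $\phi_1$ collapses for $0<z<\pi$ and the circle $\phi_2$ collapses for $\pi<z<2\pi$. The two *corners* $z=0,\pi$ are the fixed points of the torus action. The functions $U,\lambda$ and their derivatives decay exponentially as $\rho\to\infty$.

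Divide by the translation $(\ell/2,\ell/2)$ of $(\phi_1,\phi_2)$. It fixes only the corners, so the quotient has two singular points, modelled on $\mathbb C^2/\pm1$. The coordinates
$$z=2\pi x,\qquad\phi_1=\ell(y+t)/2,\qquad\phi_2=\ell(y-t)/2$$
identify $\{\rho>0\}$ with $T\times(0,\infty)$. The collapsing directions are $\mathbf y\pm\mathbf t$.

The map $\tau$ exchanges $\phi_1,\phi_2$ and shifts $z$ by $\pi$. This shift changes the sign of $U$ and preserves $\lambda$. So $\tau$ is a free isometry exchanging the singular points. All choices below are made $\tau$-equivariantly.

**Step 2: an auxiliary function.** The function $\rho^2=|\partial_{\phi_1}|^2|\partial_{\phi_2}|^2$ is smooth. On $\{\rho=0\}$, away from the corners, its Hessian is non-negative and non-zero. Hence $P(\rho^2)>0$ there.

At a corner take normal coordinates $\zeta\in\mathbb C^2$ in which $\phi_1,\phi_2$ rotate the two factors. Then $\rho^2$ is a positive multiple of $|\zeta_1|^2|\zeta_2|^2$, up to $O(|\zeta|^6)$. This quartic has Euclidean Hessian $\ge-|\zeta|^2$ and Laplacian $4|\zeta|^2$. It follows that, for some $\rho_1>0$, we have $P(\rho^2)>0$ on $\{\rho\le\rho_1\}$ except at the corners.

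Near each corner add to $\rho^2$ a cut-off copy of $\mu|\zeta|^2$, with $\mu>0$ small. We obtain $f\ge0$ with $P(f)>0$ on $\{\rho\le\rho_1\}$ and $f=\rho^2$ on $\{\rho\ge\rho_1\}$.

On the latter set $df\neq0$. As $\rho\to\infty$, we have $|\nabla^2f|=O(\rho^{1/2})$ and $|df|^2/(1+f)\sim4\rho^{1/2}$. So we can fix $K\ge4$ with
$$P(f)+\frac K4\frac{|df|^2}{1+f}\,g>0\quad\text{everywhere}. \tag{5}$$

**Step 3: resolving the singular points.** Let $s>0$ be small. Choose a logarithmic cut-off $\chi_s$ which is $0$ for $|\zeta|\le s^2$ and $1$ for $|\zeta|\ge s$, with
$$|\partial^i\chi_s|\le C|\zeta|^{-i}/|\log s|,\qquad i=1,2.$$
Replace $g$ by $g_E+\chi_s(g-g_E)$, where $g_E$ is Euclidean. Since $g-g_E=O(|\zeta|^2)$ and $\operatorname{Ric}(g)=0$, the new Ricci tensor is $O(1/|\log s|)$.

In the flat region $|\zeta|\le s^2$, insert the Eguchi–Hanson metric with standard radial coordinate $|\zeta|\ge s^4$, collapsing the Hopf circle $\mathbf y$. Cut it off to $g_E$ on $s^2/2\le|\zeta|\le s^2$. Its difference from $g_E$ has $i$-th derivatives $O(s^{16}|\zeta|^{-4-i})$, so this creates Ricci curvature $O(s^4)$.

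Call the resulting smooth metric $g_s$. Put $f_s=\mu|\zeta|^2+\chi_s\rho^2$ on $|\zeta|\le s$, and $f_s=f$ elsewhere. On Eguchi–Hanson space the Hessian of $|\zeta|^2$ has eigenvalues $2(1\pm s^{16}|\zeta|^{-4})\geq 0$, each twice. Thus, for small $s$,
$$|\operatorname{Ric}(g_s)|\le C/|\log s|,\qquad P_{g_s}(f_s)\ge\mu g_s\qquad\text{on }|\zeta|\le s. \tag{6}$$

**Step 4: a conformal change.** Take $s=\exp(-e^L)$ and $v=\delta L^{-2K}(1+f_s)^K$. Choose $\delta$ so small that $v\le\frac18$ on $W(L):=\{\rho\le5L\}$ for all large $L$. Then $K-1-2Kv\ge K/2$, and (3) gives
$$\operatorname{Ric}(e^{-2v}g_s)\ge\operatorname{Ric}(g_s)+\delta KL^{-2K}(1+f_s)^{K-1}\Big(P(f_s)+\frac K2\frac{|df_s|^2}{1+f_s}g_s\Big).$$
Outside the resolution regions this is positive by (5). Inside them it is positive for large $L$ by (6), since $e^{-L}\ll L^{-2K}$.

Multiply the metric by $L^{-3/2}$. Use $r=\rho/L$ and the coordinates (4), with $\ell_0=\ell/\sqrt2$. On $\frac14\le r\le5$ the coefficients converge to those of $g_\infty$, uniformly with all derivatives.

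The same curvature estimate, using the margin between $K/4$ and $K/2$, shows that $g_\infty$ is Ricci-positive. For large $L$ we can therefore interpolate to $g_\infty$ on $\frac14\le r\le\frac12$, keeping $\operatorname{Ric}>0$. As $\delta\to0$ we have $\kappa_2/\kappa_1\to2$, so small $\delta$ gives (i) and (ii).

Finally, $W(L)$ is obtained from $T\times(0,5]$ by adding surfaces along which $\mathbf y+\mathbf t$, $\mathbf y-\mathbf t$ or $\mathbf y$ collapses. These directions are antiperiodic, so the spin structure extends. The loops $\mathbf y,\mathbf t$ become trivial, so $\mathbf x$ generates $\pi_1$. The 2-torus action has four fixed points, so $\chi=4$. ∎

## 5. Surgery on the short circle

Write $g_\infty=e^{-2w(r)}(d\bar x^2+h)$, where
$$h=dr^2+r^{3/2}(d\bar y^2+d\bar t^2).$$
In the coordinates $\xi=(r-1,\bar y,\bar t)$, the metric $h$ equals the Euclidean metric $h_E$ along the plane $r=1$. The period of $\bar x$ is $4\pi m$, where now $m=1/(2L)$.

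Let $R$ be a fixed small multiple of $L^{-1/4}$. Thus **$m$ is a constant multiple of $R^4$**. Let $\mathcal B$ be an embedded $\xi$-ball of radius $2R$ centred on $r=1$.

**Proposition 3.** *For large $L$, the tube $S^1_x\times\mathcal B$ can be replaced by $D^2\times S^2$, with a Ricci-positive metric that equals $g_\infty$ near the boundary. The replacement is a spin surgery and depends smoothly on $L$. If $\mathcal B$ is centred on $\bar t=0$, then $\tau$ extends to a free isometric involution of the new piece.*

*Proof.* Constants below are independent of $L$.

**Step 1: an approximate metric.** On $\mathbb R^3\setminus\{\pm e_3\}$ fix a function $G\ge0$ and a closed 2-form $\Omega$ such that:

* both vanish for $|\xi|\ge\frac74$;
* within distance $\frac12$ of $\pm e_3$, we have $G=|\xi\mp e_3|^{-1}$ and $\Omega=\pm*dG$;
* both are invariant under $\xi_3\mapsto-\xi_3$.

Such an $\Omega$ exists because the two fluxes cancel. Invariance is obtained by averaging.

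Translate the centre of $\mathcal B$ to the origin, and let $G_R,\Omega_R$ be the pull-backs under $\xi\mapsto\xi/R$. The poles $\pm Re_3$ lie on $r=1$. Let $\sigma$ be the Euclidean distance to the nearer pole.

Over $\mathcal B$ minus the poles take the circle bundle, with fibre period $4\pi m$, having a connection $\omega$ of curvature $m\Omega_R$. Near $\partial\mathcal B$ identify $\omega$ with $d\bar x$. Let $\chi$ be a cut-off equal to $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put
$$V=1+\frac mRG_R,\qquad h'=h_E+\chi(\sigma/m)(h-h_E),\qquad g'=e^{-2w}\big(V^{-1}\omega^2+Vh'\big).$$

For $\sigma\le R/2$ we have $V=1+m/\sigma$. There $g_{TN}=V^{-1}\omega^2+Vh_E$ is the Ricci-flat Taub–NUT metric. It extends smoothly by one point over the pole, and $\xi$ and $\sigma$ are smooth on the extension. Hence $g'$ is smooth too.

On this region $|\nabla\xi|\le C$ and $|\nabla^2\xi|\le Cm(m+\sigma)^{-2}$. Also $w-w(1)$ and $h-h_E$ vanish at the pole. Measuring with $g_{TN}$, we get
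$$\big|\nabla^i(g'-e^{-2w(1)}g_{TN})\big|\le C(m+\sigma)^{1-i},\qquad i=0,1,2. \tag{7}$$

**Step 2: the error.** We claim that, for some $c_0>0$,
$$\operatorname{Ric}(g')\ge\Big(c_0-\frac{Cm}{(m+\sigma)^2}-\frac{Cm}{R^3}\Big)g'. \tag{8}$$
For $\sigma\le2m$, estimate (7) gives $|\operatorname{Ric}(g')|\le C/m$, which implies (8).

Near a point with $\sigma>2m$ we have $h'=h$. Choose a local gauge $\omega=d\bar x+A$ with $|\partial^iA|\le Cm\sigma^{-1-i}$. The function $V-1$ satisfies the same bounds. The coefficients of $g'$ are smooth functions of
$$a=(w,h)\quad\text{and}\quad b=(V-1,A).$$
Write $\operatorname{Ric}(a,b)$ for its Ricci tensor in these coordinates, and set $a_0=(w(1),h_E)$.

Rescale lengths by the value of $\sigma$ at the point. The 2-jet of $a-a_0$ is then $O(\sigma)$, and that of $b$ is $O(m/\sigma)$. These jets lie in a fixed compact convex set on which the Ricci tensor is a smooth function of them. Its mixed second difference is therefore $O(\sigma\cdot m/\sigma)$. Scaling back gives
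$$\operatorname{Ric}(a,b)-\operatorname{Ric}(a,0)-\operatorname{Ric}(a_0,b)+\operatorname{Ric}(a_0,0)=O(m/\sigma^2).$$

Here $\operatorname{Ric}(a,0)=\operatorname{Ric}(g_\infty)$ is uniformly positive and $\operatorname{Ric}(a_0,0)=0$. The term $\operatorname{Ric}(a_0,b)$ vanishes for $\sigma\le R/2$ and is $O(m/R^3)$ elsewhere. This proves (8).

**Step 3: absorbing the error.** Let $u=(m+\sigma)^{1/2}$. In $g_{TN}$ the radial arclength element is $V^{1/2}d\sigma$, the base spheres have radius $\sigma V^{1/2}$, and the fibre length is proportional to $V^{-1/2}$. So the Hessian of $u$ has eigenvalues
$$\frac{(\,m-\sigma,\ \ m+2\sigma,\ \ m+2\sigma,\ \ m\,)}{4(m+\sigma)^{5/2}}.$$
Consequently
$$P_{g_{TN}}(u)\ge\frac{6m+\sigma}{4(m+\sigma)^{5/2}}\,g_{TN}\ge\tfrac14(m+\sigma)^{-3/2}g_{TN}.$$
The tensor $P$ is unchanged by constant rescaling of the metric. By (7), $P_{g'}(u)$ therefore differs from $P_{g_{TN}}(u)$ by $O((m+\sigma)^{-1/2})$.

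Set
$$v=R^{7/4}\big(1-\chi(4\sigma/R)\big)u.$$
For $\sigma\le R/4$ we have $|dv|^2\le CR^{7/2}(m+\sigma)^{-1}$. Thus, for some $c_1>0$ and large $L$,
$$P_{g'}(v)-2|dv|^2g'\ge c_1R^{7/4}(m+\sigma)^{-3/2}g'.$$
This dominates the middle term of (8), because
$$m(m+\sigma)^{-2}\le m^{1/2}(m+\sigma)^{-3/2}\le CR^2(m+\sigma)^{-3/2}.$$

For $\sigma\ge R/4$, the middle term of (8) is $O(R^2)$, and $P_{g'}(v)-2|dv|^2g'=O(R^{1/4})$. Everywhere $m/R^3=O(R)$. By (3), the metric $e^{-2v}g'$ is Ricci-positive for large $L$. It equals $g_\infty$ near the boundary.

**Step 4: topology and symmetry.** The new piece has a semifree circle action over a ball, with two fixed points of opposite signs. It is therefore the complement of a tube around a free orbit of the suspended Hopf action on $S^4$. That complement is $D^2\times S^2$, and the replacement is a surgery.

The Hopf action lifts to spinors on $S^4$. So the spin structure of the new piece is periodic along the boundary orbits, and it matches ours.

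Suppose $\mathcal B$ is centred on $\bar t=0$. The curvature $m\Omega_R$ is reflection invariant and the punctured ball is simply connected. Hence $\tau$ extends uniquely from the boundary to a connection-preserving bundle map covering the reflection. By uniqueness its square is the identity. It is an isometry, and it exchanges the two added points. Over the mirror disc it acts by a constant rotation of the fibres. This rotation is a half-turn near the boundary, hence everywhere. So $\tau$ is free. ∎

Fix $\epsilon\in\{0,1\}$ and $j\ge1$. Apply Proposition 3 to $\epsilon$ balls centred on $\bar t=0$ and to $j$ pairs of balls exchanged by the reflection. Choose the constant $RL^{1/4}$ small enough that all these balls are disjoint. Call the resulting manifold $\widetilde Q_j(L)$, and put $Q_j=\widetilde Q_j/\tau$.

The first surgery kills $\mathbf x$, so $\widetilde Q_j$ is simply connected and spin. The lift (2) therefore extends over it. Thus $Q_j$ is a reduced $\mathrm{Pin}^+$ manifold.

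Each further pair of balls gives a surgery on a null-homotopic circle in the quotient. Since the double cover stays spin, this surgery adds a summand $H$. Hence
$$Q_j\cong Q_1\#(j-1)H\ \text{ rel boundary},\qquad\chi(Q_j)=2+\epsilon+2j. \tag{9}$$

Define the closed $\mathrm{Pin}^+$ manifolds
$$M_{p,j}=(\widetilde Q_j\cup_TF_p)/\tau.$$
They are non-orientable and have fundamental group $\mathbb Z/2$.

## 6. Ricci-positive Dehn filling

Let $g_T$ be the flat metric on the boundary $r=5$. The ratio of lengths $|\mathbf y|/|\mathbf x|$ is a constant multiple of $L^{3/4}$. Define $L_p$ by $|\mathbf y|/|\mathbf x|=p$.

**Proposition 4.** *Fix $\epsilon$ and $j$. For large $p$, the manifold $M_{p,j}$ has a smooth family of Ricci-positive metrics $g(L,p)$, $L\in[L_{p-1},L_p]$. They agree with the metric of $Q_j(L)$ away from a thin collar of its boundary.*

*Proof.* Let $e$ be the unit covector dual to the direction $\mathbf y+p\mathbf x$. Put $\beta=|\mathbf y+p\mathbf x|/2\pi$, so that $\beta=O(L^{-1/4})$. The formula
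$$g_F=d\varrho^2+g_T+\big((\varrho/\beta)^2-1\big)\,e\otimes e,\qquad0\le\varrho\le\beta,$$
defines a smooth flat metric on $F_p$, invariant under translations and under $\tau$.

For $v=\varrho^2-\beta^2$ we have $P(v)\ge4g_F$ and $2|dv|^2\le8\beta^2$. By (3), $e^{-2v}g_F$ is Ricci-positive for large $L$. Its boundary metric is $g_T$, and its outward second fundamental form is $\beta^{-1}e\otimes e-2\beta g_T$.

The sum of the two second fundamental forms is therefore
$$\operatorname{diag}(-\kappa_1,\kappa_2,\kappa_2)+\beta^{-1}e\otimes e-2\beta g_T. \tag{10}$$
Since $p|\mathbf x|\ge|\mathbf y|$, the direction $\mathbf y+p\mathbf x$ makes an angle of at most $\pi/4$ with $\mathbf x$. So the first term of (10) is at least $(\kappa_2-\kappa_1)/2>0$ on $\ker e$. That term is bounded and $\beta\to0$. Hence (10) is positive definite for large $p$. Apply (P) and divide by $\tau$. ∎

## 7. The eta invariants

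We compare $g(L,p)$ with a torus-invariant metric. On the double cover of $(M_{p,j},g(L,p))$, discard the part on the inner side of $r=2$. Replace it by $F_0$, with the Ricci-positive metric built as in §6 from the flat metric at $r=2$.

The boundary mean curvature of this $F_0$ tends to infinity with $L$, while that of the hypersurface $r=2$ is fixed. By (P) we obtain a psc metric on $F_0\cup F_p=Y_p\times S^1$, invariant under translations and under $\tau$. Let $N(L,p)$ be its quotient by $\tau$.

**Lemma 5.** *We have $\nu(N(L,p))=\pm2p$, with sign independent of $L$ and $p$.*

*Proof.* The metric on $Y_p\times S^1$ is invariant under translation and reflection of $t$. It is therefore a warped product $g_Y+q^2dt^2$. Decompose spinors into Fourier modes in $t$.

On the non-zero modes, consider the product of the chirality operator and $\operatorname{sign}(i\partial_t)$. It commutes with $\hat\tau$ and anticommutes with the Dirac operator. So these modes contribute nothing to $\eta$.

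On the zero mode, conjugate the Dirac operator by $q^{1/2}$. It becomes $D_Y$ on the bundle $\Gamma=1$ and $-D_Y$ on the bundle $\Gamma=-1$. By (2), $\hat\tau=\Gamma\iota$, where $\iota$ is the lifted half-turn of the Hopf action on $Y_p$. Hence
$$\eta(N(L,p))=\eta(D_Y|_{\iota=1})-\eta(D_Y|_{\iota=-1}). \tag{11}$$
This is a relative eta invariant of $Y_p/\iota=L(2p,1)$. It is constant along paths of $\iota$-invariant metrics for which $D_Y$ is invertible [APS].

Positive scalar curvature of the warped product says that $(-2\Delta+\operatorname{scal}_Y)q>0$. Since $q>0$, the operator $-2\Delta+\operatorname{scal}_Y$ is positive. So is the conformal Laplacian $-8\Delta+\operatorname{scal}_Y$. The metric on $L(2p,1)$ is thus conformal to a psc metric.

Invertibility of the Dirac operator is conformally invariant, and the space of psc metrics on $L(2p,1)$ is connected [BK]. We may therefore evaluate (11) on the round metric. By (1),
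$$\eta(N(L,p))=\pm\frac1p\sum_{\substack{0<i<2p\\ i\text{ odd}}}\frac1{2\sin^2(\pi i/2p)}=\pm\frac p2.$$
The Euler numbers of the oriented bundles $Y_p$, $p>0$, all have the same sign. So the sign here is independent of $p$. ∎

**Proposition 6.** *For fixed $\epsilon$ and $j$ there is an integer $n_0$ such that $\nu(g(L,p))=n_0\pm2p$ for all large $p$, with a fixed sign.*

*Proof.* By (G), $\nu_p:=\nu(g(L,p))$ is independent of $L\in[L_{p-1},L_p]$. At $L=L_p$ both fillings, $p$ and $p+1$, are available. Consider
$$Z=(M_{p,j},g(L,p))\sqcup N(L,p+1),$$
$$Z'=(M_{p+1,j},g(L,p+1))\sqcup N(L,p).$$
Each contains two isometric copies of the neck $E=(T/\tau)\times[3,4]$. One obtains $Z'$ from $Z$ by cutting the necks and exchanging their outer sides. We show that $\eta(Z)=\eta(Z')$, using the rotation argument from relative index theory (compare [Bu]).

Choose $\theta(r)$ equal to $0$ near $r=3$ and to $\pi/2$ near $r=4$. On the two necks, regard a spinor as a pair of spinors on $E$, and rotate this pair through the angle $\theta$. Extend by the identity on the inner sides and by the signed exchange on the outer sides.

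This defines a unitary map from spinors on $Z$ to spinors on $Z'$. It conjugates $D_{Z'}$ to
$$D_Z+c(d\theta)\otimes J,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The added term is self-adjoint, supported in the necks, and bounded independently of $L$.

In the necks, spinors are antiperiodic along the $y$-circles, which have length $O(L^{-1/4})$. The connection coefficients in the invariant orthonormal frame are bounded. Wirtinger's inequality on these circles and the Lichnerowicz formula give, for $\varphi\ne0$ and large $L$,
$$\|D_Z\varphi\|^2>\|\nabla\varphi\|^2\ge c_2L^{1/2}\int_{E\sqcup E}|\varphi|^2\ge\|(c(d\theta)\otimes J)\varphi\|^2,$$
where $c_2>0$ is independent of $L$.

Thus $D_Z+s\,c(d\theta)\otimes J$ is invertible for $0\le s\le1$. By (G), $\nu(Z)=\nu(Z')$. Lemma 5 now gives $\nu_{p+1}-\nu_p=\pm2$, with a fixed sign. ∎

## 8. Proof of Theorem A

Since $w_2(X)=0$, the manifold $X$ has a $\mathrm{Pin}^+$ structure, and it is reduced. Choose $\epsilon\equiv\chi(X)\bmod2$.

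The diffeomorphism $\psi$ descends to $\partial Q_1=T/\tau$. This manifold has finitely many $\mathrm{Pin}^+$ structures, so a power of $\psi$ preserves ours. The group $\Omega_4^{\mathrm{Pin}^+}$ is finite, so Lemma 1 applies to that power. Together with (9), it gives $d$ and $j_0$ such that, for $j\ge j_0$, the diffeomorphism type of $M_{p,j}$ depends only on $j$ and on $p\bmod d$.

In particular, the manifolds $M_{p,j_0}$ have finitely many diffeomorphism types. By (K), those with bordism class $\pm[X]$ are stably diffeomorphic to $X$. Hence there is $j_1$ such that, for every $j\ge j_1$ and **every** $p$,
$$[M_{p,j}]=\pm[X]\quad\Longrightarrow\quad M_{p,j}\cong X\#kH,\qquad 2k=2+\epsilon+2j-\chi(X). \tag{12}$$
Every sufficiently large $k$ arises from some $j\geq j_1$. Fix such a pair $k,j$.

By Propositions 4 and 6, the manifolds $M_{p,j}$ with $p$ large carry Ricci-positive metrics with $\nu=n_0\pm2p$. By §2.3, $n_0\equiv\epsilon\equiv[X]\bmod2$. So $|\nu|$ takes every sufficiently large value of this parity.

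Whenever that value is congruent to $\pm[X]$ modulo 16, (S) and (12) show that the underlying manifold is $X\#kH$. This proves the first assertion.

Finally, $|\nu|$ is a continuous integer-valued function on both moduli spaces of $X\#kH$, and it is unbounded on each. Both therefore have infinitely many connected components. ∎
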